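\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem*{metatheorem*}{Metatheorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\def\d{\,{\rm d}}
\def\n{{\mathbf n}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\T{\mathbb{T}}
\def\N{\mathcal{N}}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\curl}{curl}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[A first-order transition for the Yang--Mills--Higgs field]{Amperean attraction and a first-order phase transition for the Yang--Mills--Higgs field}
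\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Euclidean quantum field, Amperean area, Coleman--Weinberg mechanism, phase coexistence}
\subjclass[2020]{81T13, 81T08, 82B26, 60K35}

\begin{document}
\begin{abstract}
We prove that the 2D abelian Yang--Mills--Higgs field has a first-order phase transition when its quartic coupling is small compared with the square of the charge. The estimates are uniform in the ultraviolet cut-off, and the transition persists in the continuum. It is caused by the fluctuations of the gauge field, that is, by the Amperean area in Symanzik's representation. On the lattice, for the groups $U(1)$ and $SU(2)$, we also prove the first-order transitions predicted by Coleman and Weinberg in dimension 4 and by Halperin, Lubensky and Ma in dimension 3.
\end{abstract}
\maketitle

\section{Introduction}
Let $A$ be a vector field and $\Phi$ a complex function on the plane. The abelian Yang--Mills--Higgs field with charge $\alpha$ is the formal probability measure with density proportional to
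\begin{equation}\label{eq:formal}
\exp\Big(-\int \tfrac12|\curl A|^2+|\nabla\Phi+i\alpha A\Phi|^2+\tau\alpha^2|\Phi|^2+\lambda\alpha^4|\Phi|^4\Big).
\end{equation}
In Symanzik's representation \cite{Symanzik}, $\Phi$ is replaced with a gas of Brownian loops. The integration over $A$ then leaves the weight $\exp(-\frac{\alpha^2}{2}\int\n^2)$, where $\n$ is the total winding function. The integral $\int\n^2$ is the \emph{Amperean area}. It diverges logarithmically \cite{Werner}, and Sauzedde \cite{Sauzedde} showed that it is renormalised by a mass counterterm. He proposed to construct the field with $\lambda=0$ from this weight, and raised the possibility that the gauge interaction supplies a quartic term of its own.

For $\lambda>0$, existence is known. Brydges, Fr\"ohlich and Seiler \cite{BFS} constructed the field and obtained an infinite volume state from correlation inequalities. On the torus there are now other approaches \cite{BCCKM,He}, and the non-abelian field has been constructed by Bringmann, Cao, Hairer and Zhao \cite{BCHZ}. The question we address is what the gauge interaction does at large scales. We show that it acts as an \emph{attraction}, which is strong enough to make the infinite volume state non-unique.

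\begin{metatheorem*}
Fix $\lambda>0$ and let $\alpha$ be small. Uniformly in the ultraviolet cut-off, and in the continuum, there is a value $\tau_c$ of the mass parameter at which the pressure of \eqref{eq:formal} is not differentiable and two translation invariant states coexist. In the continuum, up to errors which vanish with $\alpha$,
\[
\tau_c=\frac{1}{4\pi}\Big(\log\frac{1}{2\pi\lambda}-2\Big),
\]
and the expectation of $\alpha^2\wick{|\Phi|^2}$ equals $0$ in one state and $1/(4\pi\lambda)$ in the other.

For every $\lambda>0$ and small $\alpha$, a first-order transition also occurs in the $U(1)$ and $SU(2)$ lattice Higgs models in dimensions $2$, $3$ and $4$.
\end{metatheorem*}

By scaling, the planar transition occurs for \emph{every} charge once $\lambda$ is small. At fixed charge and mass, the density of the Higgs field diverges as $\lambda\to0$ (Corollary \ref{coro}). In particular, the Amperean area cannot replace the quartic term.

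\medskip

The minimiser of the classical potential $\tau\rho+\lambda\rho^2$ over $\rho\geq0$ is continuous in $\tau$, so the jump is entirely due to fluctuations. That a gauge field should have this effect was predicted by Coleman and Weinberg \cite{CW} for scalar electrodynamics in dimension $4$, and by Halperin, Lubensky and Ma \cite{HLM} for superconductors in dimension $3$. For $SU(2)$, it is the mechanism of the first-order electroweak transition with a light Higgs boson \cite{KL,KLRS}. In dimension $2$, a first-order line has been observed numerically on the lattice \cite{CLZT}.

I am not aware of a previous proof of these predictions, nor of a proof of phase coexistence for a Yang--Mills--Higgs field in the continuum. Distinct Coulomb and Higgs phases are known to exist for abelian lattice models in higher dimensions \cite{KK,BN}, but these results do not give the order of the transition. First-order transitions have been proved for gauge models with a large number of states or a sharply peaked plaquette weight \cite{KS,vES}. Here we use the standard actions.

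The general scheme, a Peierls argument based on chessboard estimates, comes from \cite{GJS,FILS,KS}, in the form of a forbidden gap \cite{BK}. Its input is the free energy of constrained systems in infinite volume. The difficulty is that the barrier between the two phases is absent from the action. It is the finite part of a divergent integral over the gauge field, and has to be extracted uniformly in the cut-off, although the bare mass tends to $-\infty$ and the quartic coupling is only of order $\alpha^4$.

We proceed as follows. The monotonicity of Schatten norms reduces all the upper bounds to a single torus of side about $\log^2(1/\alpha)$, without creating boundary terms. On this torus, the positivity of the Amperean weight allows us to discard the infrared part of the gauge field. The Higgs field is then almost constant, and the barrier can be computed. A matching lower bound is obtained in infinite volume from a trial measure. For the ultraviolet estimates we borrow from \cite{BFS} the combination of regularised determinants with the diamagnetic inequality, and we use Nelson's argument \cite{Nelson}. For the lattice models, Laplace's method in the axial gauge is used as in \cite{Chatterjee}.

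\medskip

Some questions are left open.
\begin{itemize}
\item Continuum limits are taken along subsequences. We prove coexistence for each of them, and do not address their uniqueness.
\item We do not classify the Gibbs measures, and we prove no mass gap in the two phases.
\item In dimension $3$, and for $SU(2)$ in dimension $2$, the transition should survive when the mesh goes to $0$ at fixed couplings. This is not proved here.
\end{itemize}

Section \ref{sec:formal} explains the mechanism at a formal level, and is not used afterwards. The results are stated in Section \ref{sec:main}, and notations are gathered in Section \ref{sec:not}. In Section \ref{sec:peierls} we deduce all the results from two bounds on partition functions. These bounds are proved in Section \ref{sec:lattice} for the lattice models, and in Sections \ref{sec:lap} to \ref{sec:upper} for the planar field.

\section{Relation between the Amperean area and the order of the transition}
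\label{sec:formal}
Freeze $\Phi$ at a constant value with $\alpha^2|\Phi|^2=\rho$. Then $A$ is Gaussian, with squared mass $2\rho$. Integrating over $A$ and subtracting the mass counterterm gives the energy density
\begin{equation}\label{eq:W0}
\frac12\int_{\mathbb{R}^2}\Big(\log\Big(1+\frac{2\rho}{|k|^2}\Big)-\frac{2\rho}{1+|k|^2}\Big)\frac{\d k}{(2\pi)^2}=\frac{\rho}{4\pi}\big(1-\log(2\rho)\big).
\end{equation}
The same expression can be read on the loops. For small $\alpha$, a gas with occupation density $\rho/\alpha^2$ is dense, and $\alpha\n$ is close to a Gaussian field with covariance $2\rho/|k|^2$. Thus \eqref{eq:W0} is minus the logarithm, per unit area, of the negative exponential moment of the recentred Amperean area.

This function is concave, with an infinite slope at $0$. Adding $\tau\rho+\lambda\rho^2$ produces a potential which has a local minimum at $0$ and, for a suitable $\tau$, a second minimum of the same depth. Variations of $\rho$ cost $\alpha^{-2}|\nabla\sqrt\rho|^2$, so interfaces between the two minima are rare when $\alpha$ is small. No symmetry is broken: the transition is of liquid--gas type.

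\section{Regularisation procedure and main results}
\label{sec:main}
For a mesh $a\in\{1,\frac12,\frac14,\dots\}$ and a power of two $L\geq4$, let $\T_L=(a\mathbb{Z}/L\mathbb{Z})^d$. We write $\int f=a^d\sum_xf(x)$, and use the corresponding $L^q$ spaces. We set
\[
\hat k_\nu=\frac2a\sin\frac{ak_\nu}{2},\qquad \int_k=\int_{[-\pi/a,\pi/a]^d}\frac{\d k}{(2\pi)^d}.
\]

\subsection*{The planar model}
Here $d=2$ and $a$ is arbitrary. The variables are $\Phi(x)\in\mathbb{C}$, with the measure $\d\Phi=\prod_x(a^2\d\Phi(x))$, and angles $\theta_\nu(x)$ on the edges $(x,x+ae_\nu)$, with the uniform probability measure $\d\theta$. Let
\[
c_a=\int_k\frac{1}{1+|\hat k|^2}=\frac{\log(a^{-1})}{2\pi}+\mathrm{const}+o_{a\to0}(1),\qquad \kappa=e^{\alpha^2a^2c_a/4}.
\]
Wick powers are taken with respect to the constant $c_a$, so $\wick{|\Phi|^2}=|\Phi|^2-c_a$ and $\wick{|\Phi|^4}=|\Phi|^4-4c_a|\Phi|^2+2c_a^2$. With $S_\nu f(x)=f(x+ae_\nu)$, the renormalised magnetic Laplacian is
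\begin{equation}\label{eq:H}
H_\theta=a^{-2}\sum_{\nu=1}^2\big(2-\kappa e^{i\theta_\nu}S_\nu-\kappa S_\nu^*e^{-i\theta_\nu}\big)=-\kappa\Delta_\theta-\frac{4(\kappa-1)}{a^2},
\end{equation}
where $-\Delta_\theta\geq0$ is the usual covariant Laplacian. The subtracted mass is $\alpha^2c_a+o_{a\to0}(1)$, and has the divergence found in \cite{Sauzedde} for the Amperean area. The partition function is
\[
Z_L=\int\exp\Big(-\br{\Phi,H_\theta\Phi}-\int\big(\tau\alpha^2\wick{|\Phi|^2}+\lambda\alpha^4\wick{|\Phi|^4}\big)\Big)\prod_Pw(\theta_P)\d\Phi\d\theta .
\]
Here $\theta_P$ is the oriented sum of the angles around the plaquette $P$, and $w(t)=\sum_{j\in\mathbb{Z}}e^{-\alpha^2a^2j^2/2}e^{ijt}$ is the heat kernel.\footnote{Without $\Phi$, this is exactly the restriction to the lattice of the continuous Yang--Mills field.} We set
\[
\varrho(x)=\alpha^2\wick{|\Phi(x)|^2},\qquad W(\rho)=\frac12\int_k\log\Big(1+\frac{2\rho}{|\hat k|^2}\Big)-c_a\rho.
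\]

\subsection*{The lattice models}
Here $d\in\{2,3,4\}$ and $a=1$. Let $\mathbb{F}$ be the complex numbers or the quaternions. Its unit sphere $\mathbb{G}$ is $U(1)$ or $SU(2)$, of dimension $n=1$ or $3$. The variables are $\Phi_x\in\mathbb{F}$, with Lebesgue measure, and $U_{xy}=U_{yx}^{-1}\in\mathbb{G}$, with surface measure. With $\varrho(x)=\alpha^2|\Phi_x|^2$, we let $Z_L$ be the integral of $e^{-S}$, where $S$ is Wilson's action
\[
S=\frac{1}{2\alpha^2}\sum_P|U_P-1|^2+\sum_{\{x,y\}}|\Phi_x-U_{xy}\Phi_y|^2+\sum_x\big(\tau\varrho(x)+\lambda\varrho(x)^2\big).
\]
In this case we set
\[
W(\rho)=\frac{n(d-1)}{2}\int_k\log\Big(1+\frac{2\rho}{|\hat k|^2}\Big).
\]

\subsection*{Results}
In both settings, the pressure and the Coleman--Weinberg potential are
\[
p(\tau)=\lim_{L\to\infty}L^{-d}\log Z_L,\qquad V_\tau(\rho)=\tau\rho+\lambda\rho^2+W(\rho)\quad(\rho\geq0).
\]
The limit exists by Lemma \ref{le:chess}, and is convex in $\tau$. Since $\frac{1}{2\rho}\log(1+\frac{2\rho}{x})=\int_0^1\frac{\d t}{x+2t\rho}$, the function $V_0(\rho)/\rho$ is strictly convex. It tends to infinity with $\rho$. Its slope tends to $-\infty$ at $0$, because $\int_k|\hat k|^{-4}=\infty$ for $d\leq4$. It thus has a unique minimiser $\rho_*>0$, and we call $-\tau_*$ its minimum. Then $V_{\tau_*}\geq0$, with equality exactly at $0$ and $\rho_*$.

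In the planar model, $W$ converges locally uniformly to \eqref{eq:W0} as $a\to0$, and
\begin{equation}\label{eq:star}
\rho_*\longrightarrow\frac{1}{4\pi\lambda},\qquad \tau_*\longrightarrow\frac{1}{4\pi}\Big(\log\frac{1}{2\pi\lambda}-2\Big).
\end{equation}

The next two theorems hold for the planar model and for the lattice models.

\begin{theorem}\label{th:pressure}
There is a constant $p_0=p_0(\alpha,a)$ such that
\[
p(\tau)-p_0+\min V_\tau\underset{\alpha\to0}{\longrightarrow}0,
\]
uniformly in $a$ and locally uniformly in $(\tau,\lambda)\in\mathbb{R}\times(0,\infty)$.
\end{theorem}

\begin{theorem}\label{th:transition}
Let $\eta>0$ and let $I\subset(0,\infty)$ be compact. There is $\alpha_0>0$, which does not depend on $a$, with the following property. For all $\alpha\leq\alpha_0$ and $\lambda\in I$, the pressure is not differentiable at a point $\tau_c$ with $|\tau_c-\tau_*|\leq\eta$. At $\tau=\tau_c$ there are two translation invariant Gibbs measures $\P^\pm$ on $a\mathbb{Z}^d$ such that $\E^\pm[\varrho(0)]=-p'(\tau_c\pm)$ and
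\[
|\E^+[\varrho(0)]|\leq\eta,\qquad|\E^-[\varrho(0)]-\rho_*|\leq\eta.
\]
\end{theorem}

To pass to the continuum, we identify $\varrho$ with the distribution $a^2\sum_x\varrho(x)\delta_x$.

\begin{theorem}\label{th:continuum}
Consider the planar model, with $\lambda>0$, $0<\eta<1/(8\pi\lambda)$ and $\alpha$ small enough. Every sequence of meshes going to $0$ has a subsequence along which the following holds.
\begin{enumerate}
\item The points $\tau_c$ converge, to a limit within $\eta$ of the value in \eqref{eq:star}.
\item For $\tau$ near this limit and all large $L$, $e^{-p_0L^2}Z_L$ converges to some $\mathcal{Z}_L(\tau)\in(0,\infty)$. The continuum pressure $\lim_LL^{-2}\log\mathcal{Z}_L$ exists, equals $\lim_a(p-p_0)$, and is not differentiable at $\lim_a\tau_c$.
\item Under $\P^+$ and $\P^-$, $\varrho$ converges in law in $H^{-3}_{\rm loc}(\mathbb{R}^2)$. The two limits are translation invariant, and their expectations are within $\eta$ of $0$ and of $1/(4\pi\lambda)$ respectively.
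\end{enumerate}
\end{theorem}

\begin{corollary}\label{coro}
In the planar model, fix any $\alpha>0$ and $\eta\in(0,\frac12)$. If $\lambda$ is small enough, then for all sufficiently small $a$ there is a point $\tau_c$, within $\eta$ of $\frac{1}{4\pi}(\log\frac{1}{2\pi\lambda}-2)$, such that
\[
|4\pi\lambda\,p'(\tau_c+)|\leq\eta,\qquad|4\pi\lambda\,p'(\tau_c-)+1|\leq\eta.
\]
In particular, for any fixed $\tau$, the density $-p'(\tau\pm)$ diverges when $a\to0$ and then $\lambda\to0$.
\end{corollary}

\begin{remark}
For the lattice models, $\lambda$ may be arbitrarily large. As $\lambda\to\infty$, the equation defining $\rho_*$ gives $\rho_*\sim n^2/(18\pi^2\lambda^2)$ for $d=3$, and $\rho_*\asymp\exp(-16\pi^2\lambda/(3n))$ for $d=4$. The first comes from the cubic term of \cite{HLM}, and the second is the dimensional transmutation of \cite{CW}. The length $\rho_*^{-1/2}$ can thus be arbitrarily large compared with the mesh.
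\end{remark}

\section{Notations}
\label{sec:not}
The pair $(\tau,\lambda)$ stays in a compact subset of $\mathbb{R}\times(0,\infty)$, and $\alpha$ is small. The constants $c,C$, and those implied by $\lesssim$ and $O$, may depend on this compact set and on auxiliary parameters such as the masses $\mu,\epsilon$ below. They never depend on $\alpha$, $a$, $L$ or on the frequency cut-off $M$. We write $o(1)$ for a quantity which goes to $0$ with $\alpha$, with the same uniformity. We let $Z_L[F]$ be the partition function with a factor $F$ inserted, and $\E_L[F]=Z_L[F]/Z_L$. Throughout,
\[
\ell\ \text{is the largest power of two not exceeding}\ \log^2(1/\alpha).
\]
From $\log(1+x)\geq x-x^{3/2}$ we get $W(\rho)\geq-C\rho^{3/2}$, hence $V_\tau(\rho)\geq\lambda\rho^2/2-C$.

The rest of this section concerns the planar model. Sums over $k$ or $q$ run over the dual torus $\frac{2\pi}{L}\mathbb{Z}^2/\frac{2\pi}{a}\mathbb{Z}^2$. We set $\br k=(1+|\hat k|^2)^{1/2}$, $D=(1-\Delta)^{1/2}$ and $G=D^{-2}$. The Schatten norms are written $\|\cdot\|_r$. Note $\|G\|_r\lesssim L^{2/r}$ for $r>1$. We use four standard facts.

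$\diamond$ The difference between $L^{-2}\sum_kf(k)$ and $\int_kf$ is $O(L^{-1}\int_kh)$, where $h$ is the supremum of $|\nabla f|$ on each cell of the dual torus. For instance, $L^{-2}\sum_k\br k^{-2}=c_a+O(L^{-1})$.

$\diamond$ With $p_{\rm free}=\int_k\log(\pi/|\hat k|^2)$,
\begin{equation}\label{eq:free}
L^{-2}\log\det(\pi G)+c_a=p_{\rm free}+O(1),\qquad L^{-2}\sum_{k\neq0}\log\frac{\pi}{|\hat k|^2}=p_{\rm free}+O(L^{-1}).
\end{equation}
Indeed, the sum of $\log\br k^2$ is estimated by Poisson summation, since its fourth derivatives are bounded in $L^1$. The sum of $\log(|\hat k|^2/\br k^2)$ is estimated by the previous point.

$\diamond$ If $X$ is a polynomial of degree at most $4$ in Gaussian variables, hypercontractivity gives
\begin{equation}\label{eq:hyper}
\|X\|_{L^r(\P)}\lesssim r^2\|X\|_{L^1(\P)}\quad(r\geq1),\qquad\P(|X|>t\|X\|_{L^2(\P)})\lesssim e^{-c\sqrt t}.
\end{equation}

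$\diamond$ For a Fourier multiplier $g$, let $|g|_r=(L^{-2}\sum_k|g(k)|^r)^{1/r}$. The Kato--Seiler--Simon inequality $\|fg\|_r\leq\|f\|_{L^r}|g|_r$ for $r\geq2$ (see \cite[Theorem 4.1]{Simon}) holds on $\T_L$, by interpolation between $r=2$ and $r=\infty$. By duality, for any operator $X$, the diagonal of the kernel of $gXg'$ satisfies
\begin{equation}\label{eq:diag}
\|x\mapsto(gXg')(x,x)\|_{L^4}\leq|g|_{8/3}\,|g'|_{8/3}\,\|X\|_4 .
\end{equation}

\section{From a small torus to the phase transition}
\label{sec:peierls}
In this section we deduce our results from the following two bounds, in which $p_0$ is the same constant.

\begin{proposition}\label{prop:lower}
For each fixed $\rho>0$, it holds $p(\tau)\geq p_0-V_\tau(\rho)-o(1)$.
\end{proposition}

\begin{proposition}\label{prop:upper}
Let $f_1,\dots,f_m:\T_\ell\to[-1,1]$, with $m\leq2^d$. Set $X_j=\ell^{-d}\int f_j\varrho$ and $\bar f_j=\ell^{-d}\int f_j$. Let $\Psi:\mathbb{R}^m\to\mathbb{R}$ be $1$-Lipschitz in each variable. Then, uniformly in $f$ and $\Psi$,
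\[
\ell^{-d}\log Z_\ell\big[e^{\ell^d\Psi(X)}\big]\leq p_0+\sup_{\rho\geq0}\big(\Psi(\rho\bar f)-V_\tau(\rho)\big)+o(1).
\]
\end{proposition}

Let $L\geq\ell$, and tile $\T_L$ by closed cubes of side $\ell/2$. If $F\geq0$ is a function of $|\Phi|$ on one of these cubes, we write $F^\sharp$ for the product of its images in all the cubes, obtained by successive reflections in the faces. This makes sense on $\T_L$ and also on $\T_\ell$. Let $p_L=L^{-d}\log Z_L$.

\begin{lemma}\label{le:chess}
The sequence $p_L$ is non-increasing. For distinct cubes $b$ of the tiling, and functions $F_b$ as above,
\begin{equation}\label{eq:chess}
\E_L\Big[\prod_bF_b\Big]\leq\prod_b\Big(e^{-p\ell^d}Z_\ell[F_b^\sharp]\Big)^{2^{-d}}.
\end{equation}
Furthermore, for $d=2$, it holds $0\leq p_L-p\leq2(\ell/L)(p_\ell-p)$.
\end{lemma}
\begin{proof}
Cut the torus, along hyperplanes of sites, into $r=2L/\ell$ slabs. Share equally between adjacent slabs the terms of the action carried by these hyperplanes. Integrating over the interior of the $j$-th slab gives a kernel $T_j$, and
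\[
Z_L\Big[\prod_bF_b\Big]=\Tr(T_1\cdots T_r)\leq\prod_j\|T_j\|_r.
\]
The mirror image of a slab has kernel $T_j^*$. Thus $\|T_j\|_r^r=\Tr(T_jT_j^*)^{r/2}$ is the partition function in which the $j$-th slab is repeated by reflections. Doing so in each direction gives the chessboard estimate \cite{FILS},
\[
\E_L\Big[\prod_bF_b\Big]\leq\prod_b\big(Z_L[F_b^\sharp]/Z_L\big)^{(\ell/2L)^d}.
\]
Now $\|T\|_r\leq\|T\|_2$, and $\|T\|_2^2$ is the partition function of a torus made of two slabs. Applying this in each direction gives $Z_L[F^\sharp]\leq Z_\ell[F^\sharp]^{(L/\ell)^d}$. For $F=1$, the same argument shows that the pressure of a rectangular torus does not increase when one side is doubled. Hence $p_L$ decreases to $p$, so $Z_L\geq e^{pL^d}$, and \eqref{eq:chess} follows.

Let $d=2$. Write $Z(L_1,L_2)$ for the partition function of a rectangular torus, divided by $e^{pL_1L_2}$. Let $f(L_2)=\lim_{L_1}L_1^{-1}\log Z(L_1,L_2)\geq0$, so that $f(L)/L\to0$. The inequality $\Tr T^j\leq\|T\|^{j-1}\Tr T$, for the positive kernel $T$ of a slab of width $\ell$, gives
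\[
\log Z(L_1,L_2)\leq L_1f(L_2)+\log Z(\ell,L_2).
\]
Dividing by $L_2\to\infty$, we get $f(L_1)\leq f(\ell)\leq\ell^{-1}\log Z(\ell,\ell)$. Inserting this in the same inequality gives $\log Z(L,L)\leq2(L/\ell)\log Z(\ell,\ell)$, which is the last claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:pressure}]
The upper bound follows from $p\leq p_\ell$ and Proposition \ref{prop:upper} with $\Psi=0$. The functions $V_\tau$ are uniformly coercive and locally equicontinuous. The lower bound thus follows from Proposition \ref{prop:lower}, applied to finitely many values of $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:transition}]
We may assume $\eta<\rho_*/10$, and prove the result with $4\eta$ in place of $\eta$. By compactness (the value $a=0$ being included through \eqref{eq:W0}), there are $\delta\in(0,\eta)$ and $t\in(0,4^{-d})$ such that
\begin{equation}\label{eq:barrier}
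V_\tau(\rho)\geq t\eta\qquad\text{if }|\tau-\tau_*|\leq\delta\text{ and }\operatorname{dist}(\rho,\{0,\rho_*\})\geq\eta/2.
\end{equation}
We assume $|\tau-\tau_*|\leq\delta$ from now on.

\emph{Step 1: bad blocks are rare.} A \emph{cell} is a cube of side $\ell/4$ with corners in $\frac\ell4\mathbb{Z}^d$. A \emph{block} is a cube made of $2^d$ cells. The blocks form $2^d$ tilings, and \eqref{eq:chess} applies to each of them. In integrals over a cube, boundary sites are shared equally between the adjacent cubes. Let $\rho_Q$ be the average of $\varrho$ over the cell $Q$.

For a block $b$ and $|f|\leq1$, we deduce from \eqref{eq:chess}, Proposition \ref{prop:upper} and Theorem \ref{th:pressure} that
\begin{equation}\label{eq:expmom}
\E_L\Big[\exp\int_bf\varrho\Big]\leq e^{C\ell^d}.\qquad\text{In particular, }\E_L[\rho_Q^2]\leq C.
\end{equation}
Let $\Delta_b=\min_{r\in\{0,\rho_*\}}\max_{Q\subset b}|\rho_Q-r|$, and say that $b$ is \emph{bad} if $\Delta_b>\eta$. Apply Proposition \ref{prop:upper} with the variables $X_Q=4^{-d}\rho_Q$, $Q\subset b$, and with $\Psi=t\min(\Delta_b,\eta)$. By \eqref{eq:barrier} and $\min V_\tau\leq0$, the supremum is at most $t\eta/2-\min V_\tau$. As $\Psi=t\eta$ when $b$ is bad,
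\[
Z_\ell[\mathbf{1}_{b\text{ bad}}]\leq\exp\big(\ell^d(p-t\eta/2+o(1))\big).
\]
Among $j$ distinct blocks, at least $2^{-d}j$ belong to one tiling. By \eqref{eq:chess}, the probability that they are all bad is at most $e^{-c\ell^dj}$.

\emph{Step 2: the Peierls argument.} Two good blocks which share a cell are good for the same value of $r$. View the blocks of a two-dimensional coordinate section as the sites of a square grid. Suppose two sites are not joined by a nearest-neighbour path of good sites. By planar duality, for some $j\geq1$ there is a set of $j$ bad sites, connected through edges or corners, within distance $Cj$ of one of the two. There are at most $C^j$ such sets, so this event has probability $o(1)$.

Any two blocks are linked by at most $d$ such pairs. Hence, for any two cells and with probability $1-o(1)$, the averages $\rho_Q$ and $\rho_{Q'}$ are within $\eta$ of the same point of $\{0,\rho_*\}$. Let $\bar\varrho=L^{-d}\int\varrho$. With \eqref{eq:expmom}, we get $\E_L|\bar\varrho-\rho_Q|\leq2\eta+o(1)$, and then
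\[
\E_L\big[\operatorname{dist}(\bar\varrho,\{0,\rho_*\})\big]\leq3\eta+o(1)\leq4\eta .
\]

\emph{Step 3: the jump.} If $p$ is differentiable at $\tau$, the exponential Chebyshev inequality shows that $\bar\varrho\to-p'(\tau)$ in probability as $L\to\infty$. So $-p'(\tau)$ is within $4\eta$ of $0$ or of $\rho_*$.

We have $\min V_\tau=0$ for $\tau\geq\tau_*$, and $\min V_\tau\leq(\tau-\tau_*)\rho_*$ for $\tau\leq\tau_*$. By Theorem \ref{th:pressure} and convexity, $-p'\leq o(1)$ on $[\tau_*+\delta/2,\tau_*+\delta]$, and $-p'\geq\rho_*-o(1)$ on $[\tau_*-\delta,\tau_*-\delta/2]$. The monotone function $-p'$ must therefore jump from one neighbourhood to the other at some point $\tau_c$.

Finally, let $L\to\infty$ at points of differentiability, and let these points tend to $\tau_c$ from either side. By \eqref{eq:expmom}, the measures are tight and $\varrho(0)$ is uniformly integrable. The interaction is continuous and of finite range, so limit points $\P^\pm$ are translation invariant Gibbs measures at $\tau_c$. Since $\E_L[\varrho(0)]=-p_L'(\tau)\to-p'(\tau)$, they satisfy $\E^\pm[\varrho(0)]=-p'(\tau_c\pm)$.
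\end{proof}

\begin{proof}[Proof of Theorem \ref{th:continuum}]
For $L\geq\ell$, the convex functions $p_L-p_0$ lie between $p-p_0$ and $p_\ell-p_0$. They are thus bounded near $\tau_*$, uniformly in $a$. Along a subsequence they all converge locally uniformly, and $\tau_c$ and $p'(\tau_c\pm)$ converge too. By the last claim of Lemma \ref{le:chess}, the limits in $a$ and in $L$ commute. The two limits of $p'(\tau_c\pm)$ are distinct subgradients of the continuum pressure at $\lim\tau_c$. This proves (1) and (2).

The bound \eqref{eq:expmom} passes to $\P^\pm$. For $f$ supported in a fixed compact set, it bounds $\E^\pm[(\int f\varrho)^2]$ by a multiple of $\|f\|_\infty^2$, uniformly in $a$. Summing over a Fourier basis, we see that $\varrho$ has bounded second moments in $H^{-2}_{\rm loc}$. This gives tightness in $H^{-3}_{\rm loc}$ and convergence of the expectations. The limits are invariant under dyadic translations, hence under all translations.
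\end{proof}

\begin{proof}[Proof of Corollary \ref{coro}]
In lattice units, the law of $(\theta,\sqrt\kappa\,\Phi)$ only depends on the three numbers
\[
\alpha a,\qquad\kappa^{-1}\big(4+\alpha^2a^2(\tau-4\lambda\alpha^2c_a)\big),\qquad\kappa^{-2}a^2\alpha^4\lambda.
\]
Let $s$ be the power of two such that $1\leq\lambda s^2<4$. These numbers are unchanged if we replace $(a,\alpha,\tau,\lambda)$ with $(sa,\alpha/s,\tau',\lambda')$, for a suitable $\lambda'$ independent of $\tau$ and a suitable affine function $\tau'$ of $\tau$. As $a\to0$, we have $c_a-c_{sa}\to\frac{\log s}{2\pi}$, and thus
\[
\lambda'\to\lambda s^2,\qquad\tau'\to\tau-(1+4\lambda\alpha^2)\frac{\log s}{2\pi}.
\]
The affine relation between the two densities tends to $\varrho=s^2\varrho'-\alpha^2\frac{\log s}{2\pi}$. As $\lambda\to0$, both $\alpha/s$ and $\lambda\log s$ go to $0$. We conclude by applying Theorem \ref{th:transition} and \eqref{eq:star} to the new parameters. The last claim holds because $-p'$ is non-increasing and $\tau_c\to+\infty$.
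\end{proof}

\section{The case of the lattice models}
\label{sec:lattice}
We write ${\rm d}$ for the coboundary operator and $|\mathbb{G}|$ for the volume of $\mathbb{G}$. The constant is
\[
p_0=\log|\mathbb{G}|+n(d-1)\log\alpha+\frac n2\log\pi+\frac{n(d-1)}{2}\int_k\log\frac{2\pi}{|\hat k|^2}+\frac12\int_k\log\frac{\pi}{|\hat k|^2}.
\]
We parametrise a hemisphere of $\mathbb{G}$ by $U=(1+\alpha A)/|1+\alpha A|$, with $A\in\Im\mathbb{F}$. Then $\d U=\alpha^n(1+\alpha^2|A|^2)^{-(n+1)/2}\d A$.

\begin{proof}[Proof of Proposition \ref{prop:lower}]
By gauge invariance, we may take $\Phi_x=r_x>0$, with the measure $|\mathbb{G}|r^n\d r$. The hopping term becomes $(r_x-r_y)^2+r_xr_y|U_{xy}-1|^2$. Restrict each $U_{xy}$ to the hemisphere, and set $r=\alpha^{-1}\sqrt\rho\,\exp(\alpha h/\sqrt\rho)$. We obtain
\[
Z_L\geq\big(|\mathbb{G}|\alpha^{n(d-1)}\rho^{n/2}e^{-\tau\rho-\lambda\rho^2}\big)^{L^d}\int e^{-\frac12\|{\rm d}A\|^2-\rho\|A\|^2-\|{\rm d}h\|^2-\epsilon\|h\|^2-\mathcal{R}}\d A\d h
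\]
for any $\epsilon>0$. By Taylor's formula, $\mathcal{R}$ is a sum of $O(L^d)$ local terms, each at most $C\alpha$ times the exponential of $C$ times the sum of the neighbouring values of $|A|$ and $|h|$.

Apply Jensen's inequality under the Gaussian measure defined by the quadratic terms. The variances are bounded, so $\E|\mathcal{R}|\lesssim\alpha L^d$. For each $k\neq0$, the operator ${\rm d}^*{\rm d}$ on real one-forms has the eigenvalue $|\hat k|^2$ with multiplicity $d-1$, and the eigenvalue $0$ once. The logarithm of the Gaussian integral, per site, thus tends to
\[
\frac n2\log\frac\pi\rho+\frac{n(d-1)}{2}\int_k\log\frac{2\pi}{|\hat k|^2+2\rho}+\frac12\int_k\log\frac{\pi}{|\hat k|^2+\epsilon}.
\]
We conclude by letting $\alpha\to0$ and then $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:upper}]
Assume $\Psi(0)=0$. Open the torus into the box $\{0,\dots,\ell-1\}^d$, by deleting the non-negative terms of $S$ which involve an edge outside the box. Let $S_+$ be the sum of the remaining plaquette and hopping terms and of $\frac\lambda2\sum\varrho^2$. The integrand is at most $e^{C\ell^d-S_+}$. So the set $\{S_+>\ell^{d+1}\}$ contributes at most $\exp(C\ell^d\log(1/\alpha)-\ell^{d+1}/2)$, which is negligible since $\ell\asymp\log^2(1/\alpha)$.

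On the complement, fix the axial gauge, in which $U=1$ on the comb spanning tree. This gives a factor $|\mathbb{G}|^{\ell^d-1}$. Every other edge variable is a product of at most $C\ell$ conjugates of plaquette variables, so $|U_{xy}-1|\leq\alpha\ell^C$. Since $\alpha|\Phi_x|\leq\ell^C$, it follows that $|\Phi_x-\Phi_0|\leq\ell^C$.

With a global gauge transformation, write $\Phi_x=\sqrt\rho/\alpha+\chi_x$, where $\chi_0=0$ and $\rho\leq\ell^C$. Up to $O(\alpha\ell^C)$, the exponent of the integrand is
\[
\ell^d\big(\Psi(\rho\bar f)-\tau\rho-\lambda\rho^2\big)-\tfrac12\|{\rm d}A\|^2-\|{\rm d}\Im\chi+\sqrt\rho A\|^2-\|{\rm d}\Re\chi\|^2 .
\]
We use $\d U\leq\alpha^n\d A$, and extend the integral to all $A$ which vanish on the tree and all $\chi$ which vanish at $0$. The map $(A,\Im\chi)\mapsto A+\rho^{-1/2}{\rm d}\Im\chi$ is a bijection onto all one-forms, with Jacobian $\rho^{-n(\ell^d-1)/2}$. The Gaussian integral is therefore
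\[
\pi^{n(\ell^d-1)/2}\ \prod_j\Big(\frac{2\pi}{\lambda_j+2\rho}\Big)^{n/2}\ \ell^{d/2}\prod_{k\neq0}\Big(\frac{\pi}{|\hat k|^2}\Big)^{1/2}.
\]
Here $k\in\frac\pi\ell\{0,\dots,\ell-1\}^d$, and the $\lambda_j$ are the non-zero eigenvalues of ${\rm d}^*{\rm d}$ on real one-forms of the box. By separation of variables, these are the numbers $|\hat k|^2$, with multiplicity one less than the number of non-zero coordinates of $k$.

Replacing sums with integrals costs $o(\ell^d)$ in the logarithm, uniformly in $\rho\leq\ell^C$. There are $(d-1)\ell^d+O(\ell^{d-1})$ edges outside the tree, and $\ell^{d-1}\log(1/\alpha)=o(\ell^d)$. The remaining integral over $\Phi_0$ is on a set of volume at most $\alpha^{-C}$. Collecting the factors gives the result.
\end{proof}

\section{The planar model: the renormalised magnetic Laplacian}
\label{sec:lap}
From now on we consider the planar model. For $\mu\geq0$, let $\E^\mu$ be the expectation under which $A=(A_1,A_2)$ is the centred Gaussian field with covariance $(\mu^2-\Delta)^{-1}$, on the space of real one-forms such that
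\[
\int A_\nu=0\qquad\text{and}\qquad\sum_\nu\big(A_\nu(x)-A_\nu(x-ae_\nu)\big)=0 .
\]
This space has one mode for each $q\neq0$. If Fourier transforms are taken at the midpoints of the edges, its direction is a unit vector $e(q)$ orthogonal to $\hat q$.

Let $Z^\theta[F]$ be the integral over $\Phi$ alone in the definition of $Z_L[F]$, without the plaquette weights. The first lemma is the lattice form of Symanzik's representation, and of the diamagnetic inequality of \cite{BFS}.

\begin{lemma}\label{le:sym}
Let $F\geq0$ be a function of $|\Phi|$ with $Z^0[F]<\infty$. For all $\mu\geq0$,
\[
\frac{\sqrt{2\pi}}{\alpha L}\inf_{\theta'}\E^0\big[Z^{\alpha aA+\theta'}[F]\big]\leq Z_L[F]\leq\Big(1+\frac{\sqrt{2\pi}}{\alpha L}\Big)\E^\mu\big[Z^{\alpha aA}[F]\big],
\]
where the infimum is over constant one-forms with $|\theta'_\nu|\leq\pi a/L$. Furthermore, $\det(m-\Delta_\theta)\geq\det(m-\Delta)$ for all $\theta$ and $m>0$.
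\end{lemma}
\begin{proof}
The measure $\prod w(\theta_P)\d\theta$ has total mass $\sum_je^{-\alpha^2L^2j^2/2}\leq1+\sqrt{2\pi}/(\alpha L)$. Once it is normalised, the $\theta_P$ are the reductions modulo $2\pi$ of independent Gaussian variables of variance $\alpha^2a^2$, conditioned on their sum being in $2\pi\mathbb{Z}$. The centred part of such a family is independent of its sum. Hence $\theta=\alpha aA+\theta'$, where $A$ has mass $0$ and $\theta'$ is an independent connection with constant curvature. The part of the measure where the sum vanishes has mass $\sqrt{2\pi}/(\alpha L)$. On this part $\theta'$ is flat, hence gauge equivalent to a constant as in the statement. This gives the lower bound.

Expand the exponentials of the hopping terms into power series, and integrate over the phases of $\Phi$. This gives
\[
Z^\theta[F]=\sum_jw_F(j)\,e^{i(j,\theta)},\qquad w_F(j)\geq0,
\]
where $j$ runs over the divergence-free integer currents. The massless field is the sum of the field with mass $\mu$ and of an independent Gaussian field, which we absorb into $\theta'$. Since the Amperean weights $\E^\mu[e^{i\alpha a(j,A)}]$ are positive, $\E^\mu[Z^{\alpha aA+\theta'}[F]]$ is maximal at $\theta'=0$. This gives the upper bound. The same expansion, applied to the Gaussian integral with matrix $m-\Delta_\theta$, gives the last claim.
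\end{proof}

Fix now $\mu>0$, write $\E=\E^\mu$, and let $H=H_{\alpha aA}$. Define $Y_\nu$ by $\kappa e^{i\alpha aA_\nu}=1+i\alpha aA_\nu-\alpha^2a^2Y_\nu$. By Taylor's formula,
\begin{equation}\label{eq:Y}
Y_\nu=\tfrac12\big(A_\nu^2-\tfrac12c_a\big)+R_\nu,\qquad|R_\nu|\lesssim\alpha a\big(|A_\nu|^3+\log^{3/2}(2/a)\big).
\end{equation}
Then $H=-\Delta+DKD$, with $K=\alpha K_1+\alpha^2K_2$ and
\[
K_1=D^{-1}\sum_\nu\frac ia\big(S_\nu^*A_\nu-A_\nu S_\nu\big)D^{-1},\qquad K_2=D^{-1}\sum_\nu\big(Y_\nu S_\nu+S_\nu^*\bar Y_\nu\big)D^{-1}.
\]
Because $A$ is divergence-free, $K_1$ vanishes on constants. Therefore
\begin{equation}\label{eq:H1}
H1=\alpha^2DK_21,\qquad\alpha^{-2}\br{1,H1}=\|A\|_{L^2}^2-c_aL^2+O(\|R\|_{L^1}).
\end{equation}
The first term is responsible for the potential $W$. Indeed, for $\mu\geq0$ and $\rho\geq0$,
\begin{equation}\label{eq:WL}
\E^\mu\big[e^{-\rho(\|A\|_{L^2}^2-c_aL^2)}\big]=e^{-L^2W_{L,\mu}(\rho)},\qquad W_{L,\mu}(\rho)=\frac{1}{2L^2}\sum_{q\neq0}\log\Big(1+\frac{2\rho}{|\hat q|^2+\mu^2}\Big)-c_a\rho.
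\end{equation}

We also need truncated versions of these objects. For $M\in\{1,2,4,\dots\}\cup\{\infty\}$, let $A^M$ be the projection of $A$ on the modes $|\hat q|\leq M$, and let
\[
c^M=c_a-L^{-2}\sum_{|\hat q|>M}\frac{1}{|\hat q|^2+\mu^2},\qquad\kappa_M=e^{\alpha^2a^2c^M/4},\qquad m_M=\frac{4(\kappa_M-1)}{a^2}.
\]
Note $|c^M|\lesssim\log(2\min(M,1/a))$. We define $H^M,K^M,K_i^M,R^M$ as above, with $(A^M,c^M)$ in place of $(A,c_a)$. By \eqref{eq:H}, the operator $H^M+m_M$ is $\kappa_M$ times a non-negative covariant Laplacian. For $M\geq3/a$ the truncation has no effect, and the superscript $\infty$ is omitted.

For two operators and a number, set
\[
N(X_1,X_2,s)=\|D^{1/8}X_1D^{1/8}\|_4+\|D^{1/8}X_2D^{1/8}\|_2+|s|.
\]

\begin{lemma}\label{le:stoch}
There are deterministic numbers $e_M$, and a number $E_a$ which only depends on $a$, such that
\begin{equation}\label{eq:eM}
|e_\infty-E_a|\lesssim1,\qquad|\alpha^2e_M+m_Mc_a|\lesssim\log^3(2M),
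\end{equation}
and such that the following holds. Let
\begin{align*}
s^M&=\Tr K_2^M-\tfrac12\Tr(K_1^M)^2-\alpha\Tr(K_1^MK_2^M)-e_ML^2,\\
\N&=1+\alpha^{-1}\|R\|_{L^1}+N(K_1,K_2,s)+\sup_{M<\infty}M^{1/10}N(K_1-K_1^M,K_2-K_2^M,s-s^M).
\end{align*}
Then, for all $t>0$,
\begin{equation}\label{eq:stoch}
\E\big[\|K_1\|_4^4+\|K_2\|_2^2+|s|+\alpha^{-1}\|R\|_{L^1}\big]\lesssim L^2,\qquad\P(\N>t)\lesssim e^{-c\sqrt t/L}.
\end{equation}
\end{lemma}
\begin{proof}
We estimate the differences between the full and the truncated objects. The same computations bound the full objects, with the powers of $M$ replaced with $1$.

\emph{Step 1: the operator $K_1$.} The mode $q$ of $A$ maps the frequency $k$ to $k+q$, with the coefficient
\[
\frac{e(q)\cdot v}{\br k\br{k+q}},\qquad v_\nu=\frac2a\sin\big(a(k_\nu+q_\nu/2)\big).
\]
We have $|v-\hat q|\leq2|\hat k|$ and $|v+\hat q|\leq2|\widehat{k+q}|$. As $e(q)\cdot\hat q=0$,
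\begin{equation}\label{eq:transverse}
|e(q)\cdot v|\leq2\min(\br k,\br{k+q}).
\end{equation}
Note also $\br k+\br{k+q}\asymp\br k+\br q$. Let $X=D^{1/8}(K_1-K_1^M)D^{1/8}$. By stationarity, $\E[X^2]$ is a Fourier multiplier. By \eqref{eq:transverse}, it is bounded by a constant times
\[
L^{-2}\sum_{|\hat q|>M}\br q^{-2}(\br k+\br q)^{-3/2}\lesssim M^{-1/4}\br k^{-5/4}.
\]
For a centred Gaussian self-adjoint matrix, Isserlis' formula and $\Tr(BB'BB')\leq\Tr(B^2B'^2)$ give $\E\Tr X^4\leq3\Tr(\E[X^2])^2$. Hence $\E\|X\|_4^4\lesssim L^2M^{-1/2}$. The bound on the multiplier, taken without weights, also gives $\E\|K_1^M\|_2^2\lesssim L^2\log^2(2/a)$.

\emph{Step 2: the operator $K_2$.} Since $L^{-2}\sum_k\br k^{-7/4}\br{k+q}^{-7/4}\lesssim\br q^{-3/2}$, every function $y$ satisfies
\[
\|D^{-7/8}yS_\nu D^{-7/8}\|_2\lesssim\|D^{-3/4}y\|_{L^2}.
\]
The functions $A_\nu^2-c_a/2$ and $(A_\nu^M)^2-c^M/2$ have the same expectation, which is bounded. In the orthonormal Fourier basis, the coefficient of index $q$ of their difference has variance at most
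\[
CM^{-1/2}L^{-2}\sum_k\br k^{-3/2}\br{k+q}^{-3/2}\lesssim M^{-1/2}\br q^{-1}.
\]
By \eqref{eq:Y}, $\|R^M_\nu(x)\|_{L^r(\P)}\lesssim\alpha a^{3/4}r^{3/2}$. Since we may assume $M<3/a$, we obtain
\[
\E\|D^{1/8}(K_2-K_2^M)D^{1/8}\|_2^2\lesssim L^2M^{-1/2}.
\]

\emph{Step 3: the traces.} The kernel of $K_1^M$ is antisymmetric. Apart from the contribution of $R^M$, that of $K_2^M$ is symmetric. Thus $|\Tr(K_1^MK_2^M)|\lesssim\|K_1^M\|_2\|R^M\|_{L^2}$. The contribution of $R^M$ to $\Tr K_2^M$ is $O(\log(2/a)\|R^M\|_{L^1})$. Both terms are $O(a^{1/2}r^2L^2)$ in $L^r(\P)$.

Let $c'_L=L^{-2}\sum_k\cos(ak_1)\br k^{-2}=c_a+O(1)$. What remains of $\Tr K_2^M-\frac12\Tr(K_1^M)^2$ is
\[
\sum_{0<|\hat q|\leq M}\pi_L(q)|\hat A(q)|^2-c'_Lc^ML^2,
\]
where $\hat A(q)$ are the orthonormal Fourier coefficients, $\pi_L(q)=e(q)\cdot\Pi_L(q)e(q)$, and
\[
\Pi_L(q)=c'_L\,{\rm Id}-L^{-2}\sum_k\frac{v\otimes v}{\br k^2(\br k^2+\br{k+q}^2)}.
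\]
Here we used $\frac1{xy}=(\frac1x+\frac1y)\frac1{x+y}$ and the symmetry $k\mapsto-k-q$. This formula defines $\Pi_L(q)$ for all $q\in[-\pi/a,\pi/a]^2$, and also for $L=\infty$, with $\int_k$ in place of $L^{-2}\sum_k$.

Its two terms diverge as $a\to0$, but the divergences cancel. Indeed, $\Pi_L(0)=\frac12L^{-2}\sum_k\nabla^2\log\br k^2$ is a Riemann sum of a function with integral $0$ and gradient $O(\br k^{-3})$, so it is bounded. Moreover,
\begin{equation}\label{eq:Pi}
|\nabla\Pi_L(q)|\lesssim L^{-2}\sum_k\frac{1}{\br k^2(\br k+\br q)}\lesssim\frac{\log(2\br q)}{\br q},\qquad\text{hence}\qquad|\Pi_L(q)|\lesssim\log^2(2\br q).
\end{equation}
We define
\[
e_M=L^{-2}\sum_{0<|\hat q|\leq M}\frac{\pi_L(q)}{|\hat q|^2+\mu^2}-c'_Lc^M,\qquad E_a=\int_q\frac{\pi_\infty(q)}{\br q^2}-c'_\infty c_a .
\]
Up to the terms involving $R$ and $R^M$, the variable $s-s^M$ is then a centred quadratic form. Its variance is at most $C\sum_{|\hat q|>M}\log^4(2\br q)\br q^{-4}\lesssim L^2M^{-1}$.

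This proves the first part of \eqref{eq:stoch}. With \eqref{eq:hyper}, and bounding the supremum over dyadic $M$ by a sum, we get $\|\N\|_{L^r(\P)}\lesssim r^2L^2$ for all $r\geq1$. This gives the second part.

\emph{Step 4: the constants.} The second bound in \eqref{eq:eM} follows from \eqref{eq:Pi}, from $c'_L=c_a+O(1)$, and from $m_M=\alpha^2c^M+O(a^2\log^2(2M))$.

For the first one, write $\pi_L=c'_L-b_L$, so that
\[
e_\infty=c'_L\Big(L^{-2}\sum_{q\neq0}\frac{1}{|\hat q|^2+\mu^2}-c_a\Big)-L^{-2}\sum_{q\neq0}\frac{b_L(q)}{|\hat q|^2+\mu^2}.
\]
The bracket is bounded, and so is $c'_L-c'_\infty$. By \eqref{eq:transverse}, the summand defining $b_L(q)$ has a gradient in $k$ at most $C\br k^{-1}(\br k+\br q)^{-2}$. Thus $|b_L(q)-b_\infty(q)|\lesssim\br q^{-1}$, and
\[
e_\infty=L^{-2}\sum_{q\neq0}\frac{\pi_\infty(q)}{|\hat q|^2+\mu^2}-c'_\infty c_a+O(1).
\]
By \eqref{eq:Pi}, replacing $\mu$ with $1$ costs $O(1)$. The summand is bounded, and its gradient is $O(\log^2(2\br q)\br q^{-3})$ for $|q|\geq1$. Replacing the sum with the integral thus costs $O(1)$ as well.
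\end{proof}

For the planar model, the constant in Propositions \ref{prop:lower} and \ref{prop:upper} is
\[
p_0=p_{\rm free}-\alpha^2E_a .
\]

\section{The planar model: lower bound in infinite volume}
\label{sec:lower}
\begin{proof}[Proof of Proposition \ref{prop:lower}]
We start from the lower bound in Lemma \ref{le:sym}, and apply the Gibbs variational inequality with the following trial measure. The field $A$ has mass $\mu=\sqrt{2\rho}$. Given $A$, we set $\Phi=\sqrt\rho/\alpha+\chi$, where $\chi$ is a centred circular complex Gaussian field with covariance
\[
\Gamma=G_\epsilon^{1/2}\,g\,G_\epsilon^{1/2},\qquad G_\epsilon=(\epsilon^2-\Delta)^{-1},\qquad g=1-\psi(\alpha K_1).
\]
Here $\epsilon\in(0,1)$ is fixed and $\psi(t)=\max(-\frac12,\min(t,\frac12))$.\footnote{The truncation $\psi$ is needed because, in a large volume, $\alpha K_1$ has large eigenvalues.}

The constant $\theta'$ of Lemma \ref{le:sym} changes $H$ by an operator of norm $O(1/(aL))$. It does not contribute as $L\to\infty$ with $a,\alpha$ fixed. We thus have to bound from above the sum of three terms.

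$\diamond$ The first is the relative entropy of $\P^\mu$ with respect to $\P^0$, plus $\rho\alpha^{-2}\E\br{1,H1}$. As $\P^\mu$ is the tilt of $\P^0$ by $e^{-\rho\|A\|_{L^2}^2}$, we deduce from \eqref{eq:H1}, \eqref{eq:WL} and \eqref{eq:stoch} that it equals $L^2(W_{L,0}(\rho)+O(\alpha))$. Moreover $W_{L,0}(\rho)\to W(\rho)$ as $L\to\infty$.

$\diamond$ The second is the expectation of the potential. With $\delta(x)=\Gamma(x,x)-c_a$, it equals
\[
\E\int\Big(\tau(\rho+\alpha^2\delta)+\lambda(\rho^2+4\rho\alpha^2\delta+2\alpha^4\delta^2)\Big).
\]
By \eqref{eq:diag} and \eqref{eq:stoch}, $\E\|\delta\|_{L^4}^4\lesssim L^2$. This term is therefore $L^2(\tau\rho+\lambda\rho^2+O(\alpha^2))$.

$\diamond$ The third is the expectation of the energy of $\chi$ minus its entropy,
\[
\mathcal{F}=\Tr(H\Gamma)-\Tr1-\log\det(\pi\Gamma).
\]
Write $G_\epsilon^{1/2}=(1+B)D^{-1}$, where $B$ is a multiplier of order $\br k^{-2}$. Then
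\begin{align*}
\mathcal{F}={}&\sum_k\Big(\log\frac{|\hat k|^2+\epsilon^2}{\pi}-\frac{\epsilon^2}{|\hat k|^2+\epsilon^2}\Big)+\Tr\big((1+K)g-1-\log g\big)\\
&-\epsilon^2\Tr\big(G_\epsilon(g-1)\big)+\Tr\big((BK+KB+BKB)g\big).
\end{align*}
By H\"older's inequality, the second line is $O(\alpha L^{3/2}\|K_1\|_4+\alpha^2L\|K_2\|_2)$, so its expectation is $O(\alpha L^2)$. The sum over $k$, divided by $L^2$, tends to at most $-p_{\rm free}+C_0\epsilon^2$, with $C_0$ universal. For all real $t$,
\[
(1+t)(1-\psi(t))-1-\log(1-\psi(t))=t-\frac{t^2}2+\frac{t^3}3+O(t^4),\qquad\psi(t)=t+O(t^2).
\]
As $\Tr K_1=\Tr K_1^3=0$ by antisymmetry, we get
\[
\Tr\big((1+K)g-1-\log g\big)=\alpha^2(e_\infty L^2+s)+O\big(\alpha^4\|K_1\|_4^4+\alpha^4\|K_2\|_2\|K_1\|_4^2\big).
\]
By Lemma \ref{le:stoch}, the expectation of this is $L^2(\alpha^2E_a+O(\alpha^2))$.

Altogether, $p(\tau)\geq p_0-V_\tau(\rho)-C_0\epsilon^2-O(\alpha)$. We let $\alpha\to0$ and then $\epsilon\to0$.
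\end{proof}

\section{The planar model: upper bound on the small torus}
\label{sec:upper}
In this section $L=\ell$, $\mu\in(0,1)$ is fixed, and $\Psi(0)=0$. We set $F=e^{\ell^2\Psi(X)}$. We decompose $\Phi=\Phi_0+\chi$, with $\Phi_0$ constant and $\int\chi=0$, and we set $\rho=\alpha^2|\Phi_0|^2$. Note
\begin{equation}\label{eq:signs}
F\leq\sum_{\sigma\in\{\pm1\}^m}\exp\Big(\int\sum_j\sigma_jf_j\varrho\Big).
\end{equation}
For an operator $X$, let $t(X)=\Tr(X-X^2/2+X^3/3)$. Expanding $K^M$ gives
\[
t(K^M)=\alpha^2(e_M\ell^2+s^M)+\alpha^4\Tr\Big((K_1^M)^2K_2^M-\tfrac12(K_2^M)^2+\alpha K_1^M(K_2^M)^2+\tfrac{\alpha^2}3(K_2^M)^3\Big).
\]
By H\"older's inequality,
\begin{equation}\label{eq:t}
|t(K)-\alpha^2e_\infty\ell^2|\lesssim\alpha^2\N^3,\qquad|t(K)-t(K^M)-\alpha^2(e_\infty-e_M)\ell^2|\lesssim\N^3M^{-1/10}.
\end{equation}

We first prove a rough bound which holds for every gauge field. It is essential that $\N$ and $\alpha^{-1}$ only enter through their logarithms.

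\begin{lemma}\label{le:rough}
For every $A$, with $u=\N/\alpha$,
\[
Z^{\alpha aA}\big[Fe^{\ell^2\rho}\big]\leq\exp\big(p_0\ell^2+C\log^7u\big).
\]
\end{lemma}
\begin{proof}
Let $M$ be the power of two in $[u^{500},2u^{500})$. Set $m'=m_M+\alpha^2$ and $B=(m'-1)G$. Then $|m'|\lesssim\alpha^2\log u$, and
\[
1+B+K^M=D^{-1}(H^M+m')D^{-1}\geq\alpha^2G\geq u^{-2}G.
\]
On the other hand, $B+K^M\geq-CuD^{-1/4}\geq-\frac12-Cu^8G$. Adding $Cu^{10}$ times the first inequality to the second, we obtain $1+B+K^M\geq u^{-11}$.

Since $\|K-K^M\|_4\leq uM^{-1/10}\leq u^{-49}$, Lemma \ref{le:det} applies with the parameter $u^{11}$. It shows $1+B+K\geq u^{-11}/2$. Together with \eqref{eq:t}, it also gives
\[
\log\det(1+B+K)\geq\log\det(1+B+K^M)+\alpha^2(e_\infty-e_M)\ell^2-C.
\]
By the last claim of Lemma \ref{le:sym},
\[
\log\det(1+B+K^M)\geq\sum_k\log\frac{\kappa_M|\hat k|^2+\alpha^2}{\br k^2}\geq-\ell^2\big((1-\alpha^2)c_a+C\log u\big).
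\]
Here we used $|\log\kappa_M|\lesssim a^2\log u$, and $\log(1-x)\geq-x-Cx^2\log(1/\alpha)$ for $0\leq x\leq1-\alpha^2$. With \eqref{eq:free} and \eqref{eq:eM}, we deduce
\begin{equation}\label{eq:norm}
e^{m'c_a\ell^2}\int e^{-\br{\Phi,(H+m')\Phi}}\d\Phi=\frac{e^{m'c_a\ell^2}\det(\pi G)}{\det(1+B+K)}\leq\exp\big(\ell^2(p_0+C\log^3u)\big).
\end{equation}

By \eqref{eq:signs}, $Z^{\alpha aA}[Fe^{\ell^2\rho}]$ is at most \eqref{eq:norm} times a sum of $2^m$ expectations of the form considered in Lemma \ref{le:nelson}(ii), with $b=\tau-m'/\alpha^2-\sum_j\sigma_jf_j=O(\log u)$. The covariance is $D^{-1}(1+B+K)^{-1}D^{-1}$, and $\|(1+B+K)^{-1}-1\|_4\leq u^{13}$. These expectations are thus at most $\exp(C\log^6u)$. As $\ell\leq\log^2u$, this concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:upper}]
By Lemma \ref{le:sym}, and since $\log(1/\alpha)=o(\ell^2)$, it suffices to bound $\E[Z^{\alpha aA}[F]]$. The supremum in the statement is non-negative. We may therefore discard any contribution which is at most $\exp(p_0\ell^2)$.

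\emph{Step 1: large fields.} By Lemma \ref{le:rough} and the tail bound in \eqref{eq:stoch}, the event $\N>\alpha^{-1/8}$ contributes at most $\exp(p_0\ell^2-\alpha^{-1/20})$. Outside this event, by Lemma \ref{le:rough} again, the set $\rho>\alpha^{-1/8}$ contributes at most $\exp(p_0\ell^2-\alpha^{-1/8})$. We now assume
\[
\N\leq\alpha^{-1/8}\qquad\text{and}\qquad\rho\leq\alpha^{-1/8}.
\]

\emph{Step 2: the Gaussian integral over $\chi$.} Let $P$ be the projection on functions with zero mean, and let $B=-PG$, so that $1+B\geq c\ell^{-2}$. We apply Lemma \ref{le:det} to the operators $PKP$ and $0$, with the parameter $C\ell^2$. The difference $K-PKP$ has rank at most $2$ and norm $O(\alpha\N)$. By \eqref{eq:t}, we thus have $t(PKP)=\alpha^2e_\infty\ell^2+o(1)$. With \eqref{eq:free} and \eqref{eq:eM},
\[
\int e^{-\br{\chi,H\chi}}\d\chi=\frac{\det(1+B)}{\det(1+B+PKP)}\prod_{k\neq0}\frac{\pi}{|\hat k|^2}=\exp\big(\ell^2(p_0+o(1))\big).
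\]
Let $\E'$ be the corresponding Gaussian expectation. Its covariance has the form $D^{-1}(1+X')D^{-1}$, with $\|X'\|_4\leq\ell^C$.

\emph{Step 3: the Higgs field is almost constant.} By \eqref{eq:H1}, and since $\rho\|R\|_{L^1}=o(1)$, the remaining part of the integrand is $\exp(-\rho(\|A\|_{L^2}^2-c_a\ell^2)+\Xi+o(1))$, where
\[
\Xi=\ell^2\Psi(X)-\int\big(\tau\alpha^2\wick{|\Phi|^2}+\lambda\alpha^4\wick{|\Phi|^4}\big)-2\alpha^2\Re\big(\Phi_0\br{D\chi,K_21}\big).
\]
Let $\Xi_0=\ell^2(\Psi(\rho\bar f)-\tau\rho-\lambda\rho^2)$. Expand the Wick powers of $\Phi_0+\chi$ by the binomial formula. Each term which involves $\chi$ has a coefficient at most $C\alpha(1+\rho)^{3/2}$. The last term of $\Xi$ is Gaussian, with standard deviation at most $\alpha\sqrt\rho\,\N\ell^C$.

By Lemma \ref{le:nelson}(i) and the Lipschitz property of $\Psi$, it follows that $|\Xi-\Xi_0|$ is bounded by the sum of the absolute values of $m+2$ polynomials of degree at most $4$, each with $L^2(\P')$ norm at most $\alpha^{1/2}$. By \eqref{eq:hyper},
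\[
\P'(|\Xi-\Xi_0|>1)\lesssim\exp(-c\alpha^{-1/4}).
\]
By \eqref{eq:signs}, the Cauchy--Schwarz inequality and Lemma \ref{le:nelson}(ii) with $u=\alpha^{-2}$, we have $\E'[e^{2\Xi}]\leq\exp(C\log^6(1/\alpha))$. Therefore
\begin{equation}\label{eq:Xi}
\E'[e^\Xi]\leq e^{\Xi_0+1}+\exp(-c\alpha^{-1/4}).
\end{equation}

\emph{Step 4: the integral over $A$ and $\Phi_0$.} The right-hand side of \eqref{eq:Xi} does not depend on $A$. We now drop the restriction on $\N$, and \eqref{eq:WL} produces the factor $e^{-\ell^2W_{\ell,\mu}(\rho)}$. Replacing the sum in $W_{\ell,\mu}$ with an integral costs $O(\rho/\ell)$. Replacing then $\mu$ with $0$ costs at most
\[
\frac12\int_q\log\Big(1+\frac{2\rho\mu^2}{|\hat q|^4}\Big)\leq C_0\mu\sqrt\rho,
\]
with $C_0$ universal. In particular, $W_{\ell,\mu}(\rho)\geq-C\alpha^{-3/16}$, so the second term of \eqref{eq:Xi} can be discarded.

The measure of the constant mode is $\pi\ell^2\alpha^{-2}\d\rho$, and its total mass on our range is $e^{o(\ell^2)}$. We obtain
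\[
\ell^{-2}\log Z_\ell[F]\leq p_0+\sup_{\rho\geq0}\Big(\Psi(\rho\bar f)-V_\tau(\rho)+C_0\mu\sqrt\rho+C\rho/\ell\Big)+o(1).
\]
Since $V_\tau(\rho)\geq\lambda\rho^2/2-C$, for small $\alpha$ the supremum is attained in a bounded set which does not depend on $\mu$. We conclude by letting $\alpha\to0$ and then $\mu\to0$.
\end{proof}

\appendix
\section{Stability of determinants, and Nelson's estimate}

Recall $t(X)=\Tr(X-X^2/2+X^3/3)$.

\begin{lemma}\label{le:det}
Let $u\geq1$, and let $B,K,K'$ be self-adjoint matrices such that $\|B\|_{4/3}$, $\|K\|_4$ and $\|K'\|_4$ are at most $u$. Assume $1+B+K'\geq1/u$ and $\|K-K'\|_4\leq1/(2u)$. Then $1+B+K\geq1/(2u)$, and
\[
\big|\log\det(1+B+K)-\log\det(1+B+K')-t(K)+t(K')\big|\lesssim u^4\|K-K'\|_4 .
\]
\end{lemma}
\begin{proof}
For $r\in[0,1]$, let $J=K'+r(K-K')$ and $X=B+J$. Then $1+X\geq1/(2u)$. The derivative in $r$ of $\log\det(1+X)-t(J)$ is the trace of $K-K'$ against
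\[
(1+X)^{-1}-1+J-J^2=-B+B^2+BJ+JB-X^3(1+X)^{-1}.
\]
The norm $\|\cdot\|_{4/3}$ of this matrix is $O(u^4)$.
\end{proof}

The next lemma is Nelson's estimate \cite{Nelson}, for a Gaussian field whose covariance differs from $G$.

\begin{lemma}\label{le:nelson}
Let $u\geq L$. Let $\chi$ be a centred circular complex Gaussian field on $\T_L$, with covariance $\Gamma=D^{-1}(1+X)D^{-1}$ and $\|X\|_4\leq u$.
\begin{enumerate}
\item[(i)] For $i,j\leq2$ and $|f|\leq1$, the $L^2(\P)$ norm of $\int f\wick{\bar\chi^i\chi^j}$ is at most $u^C$.
\item[(ii)] Assume $L\leq\log^2u$. Let $\Phi=z+\chi$, for a constant $|z|\leq u$, and let $b$ be a real function with $|b|\lesssim\log u$. Then
\[
U=\int\big(\lambda\alpha^4\wick{|\Phi|^4}+\alpha^2b\,\wick{|\Phi|^2}\big)-\frac{\alpha^2}{L^2}\Big|\int\Phi\Big|^2\qquad\text{satisfies}\qquad\E[e^{-4U}]\leq\exp(C\log^6u).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
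Let $\chi_M$ and $G_M$ be the restrictions of $\chi$ and $G$ to the modes $|\hat k|\leq M$. The Wick powers of $\chi_M$ are taken with respect to the constant $c_a-(G-G_M)(0,0)$, which is $O(\log(2M))$. We claim
\begin{equation}\label{eq:wickM}
\Big\|\int f\big(\wick{\bar\chi^i\chi^j}-\wick{\bar\chi_M^i\chi_M^j}\big)\Big\|_{L^2(\P)}\leq u^CM^{-1/4}.
\end{equation}

Let $\delta(x)$ and $\delta_M(x)$ be the variances of $\chi(x)$ and $\chi_M(x)$, minus their respective Wick constants. By \eqref{eq:diag}, both are $O(u)$ in $L^4$, and $\|\delta-\delta_M\|_{L^4}\lesssim uM^{-1/4}$. Now $\wick{\bar\chi^i\chi^j}$ is a fixed linear combination of the terms $\delta^l\wick{\bar\chi^{i-l}\chi^{j-l}}_\Gamma$ with $l\leq2$, where the subscript denotes Wick ordering for the true covariance. The same holds for $\chi_M$.

The norm of an element of the $r$-th chaos with a given kernel is increasing in the covariance, and $\Gamma\leq(1+u)G$. For $h\in L^2$ and $1\leq r=i+j\leq4$, we thus have
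\[
\Big\|\int h\big(\wick{\bar\chi^i\chi^j}_\Gamma-\wick{\bar\chi_M^i\chi_M^j}_\Gamma\big)\Big\|_{L^2(\P)}^2\lesssim u^r\|h\|_{L^2}^2\int|G(0,\cdot)^r-G_M(0,\cdot)^r|\leq u^C\|h\|_{L^2}^2M^{-1/2}.
\]
The last step uses the Hausdorff--Young inequality, by which the two kernels are bounded in $L^4$ and their difference is $O(M^{-1/2})$ in $L^4$. Each of the two Wick powers obeys the same bound separately, without the factor $M^{-1/2}$. Taking $h=f\delta^l$ and $h=f(\delta^l-\delta_M^l)$ proves (i) and \eqref{eq:wickM}.

Define $U_M$ as $U$, with $\Phi_M=z+\chi_M$. By \eqref{eq:wickM}, $\|U-U_M\|_{L^2(\P)}\leq u^CM^{-1/4}$. We have $L^{-2}|\int\Phi_M|^2\leq\int|\Phi_M|^2$. Minimising a quadratic polynomial in $\alpha^2|\Phi_M(x)|^2$, we get $U_M\geq-CL^2\log^2M$ for $M\geq u$. By \eqref{eq:hyper}, there is $C'$ such that for all dyadic $M\geq u^{C'}$,
\[
\P(U<-C\log^6M)\leq\P(|U-U_M|>1)\lesssim\exp(-cM^{1/16}).
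\]
Summing over these values of $M$ gives (ii).
\end{proof}

\end{document}
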